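\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\tG}{\tilde{\Gamma}}
\newcommand{\U}{{\rm U}}
\newcommand{\V}{{\rm V}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\ts}{\otimes}
\newcommand{\ra}{\rightarrow}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
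\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{A Tensor Lemma and Holonomic Eigenforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all $q$-series which satisfy a modular linear
differential equation, of any complex weight, and have an Euler factor
at infinitely many primes. They are sums of derivatives and Eichler
integrals of classical modular forms. For $p$-adic eigenforms we obtain
a necessary and sufficient condition for classicality, with no
assumption on the slope, on overconvergence, or on the Galois
representation.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, and let $f=\sum a_nq^n$ be a non-zero $p$-adic
modular form in the sense of Katz, with coefficients in a finite
extension of $\Q_p$. We call $f$ an \emph{eigenform} if it is an
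eigenvector for the diamond operators and for $T_\ell$ for almost all
primes $\ell$. Its weight is then a character of $\Z_p^\times$, and we
write $\kappa$ for the derivative of this character at $1$. Every point
of the eigencurve gives such a form, and so does every overconvergent
eigenform of infinite slope. We call a $q$-series \emph{classical} if it
is the expansion of a holomorphic modular form on a congruence
subgroup. The first criterion for classicality was the following.

\begin{thm}{\bf (Coleman \cite{Co}).}
An overconvergent $\U_p$-eigenform of integral weight $k$ and of slope
less than $k-1$ is classical.
\end{thm}

Kassaei \cite{Ka} obtained this by analytic continuation and gluing,
building on Buzzard \cite{Bu}, and the method has since reached many
Shimura varieties \cite{BPS}. At larger slopes there are non-classical
eigenforms, so one has to ask what else singles out the classical ones.
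The answer of Kisin \cite{Ki} in finite slope, and of Pan \cite{Pa} in
any slope, is that the Galois representation should be de Rham. Jiang
\cite{Ji1,Ji2} has extended this to Hilbert modular forms.

Our aim is to give an answer in terms of the function $f$ itself. Put
$\theta=q\,d/dq$, let $E_2=1-24q-\cdots$ and $j$ be the usual series,
and set
\[
\partial_\kappa=(\theta j)^{-1}\Big(\theta-\frac{\kappa}{12}E_2\Big).
\]
We say that a series $f$ is \emph{holonomic of weight $\kappa$} if
$f,\partial_\kappa f,\partial_\kappa^2f,\dots$ are linearly dependent
over the rational (equivalently, the algebraic) functions of $j$. Since
$\partial_\kappa=\eta^{2\kappa}\circ(d/dj)\circ\eta^{-2\kappa}$, this
says that $f$, viewed as a section of $\omega^\kappa$, solves an
algebraic linear differential equation on the modular curve. The
equation may have any order and any singularities.

\begin{thm}\label{padic}
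Let $f$ be a $p$-adic eigenform of weight $\kappa$. Then $f$ is
holonomic of weight $\kappa$ if and only if either
\begin{enumerate}
\item $\kappa$ is an integer $\geq1$ and $f$ is classical of weight
$\kappa$, or
\item $\kappa$ is an integer $\leq0$ and $\theta^{1-\kappa}f$ is
classical of weight $2-\kappa$.
\end{enumerate}
\end{thm}

The second case includes the forms which obstruct Coleman's argument at
the critical slope. Theorem \ref{padic} comes from a statement about
arbitrary formal series. Let $\U_\ell f=\sum a_{\ell n}q^n$ and
$\V_\ell f=f(q^\ell)$. We say that $f\in\C[[q]]$ is \emph{Eulerian at
$\ell$} if
\[
R(\U_\ell)f\in\C[[q^\ell]]\quad\text{for some non-zero }R(x)\in\C[x].
\]
This holds, with $R$ of degree one, if $f$ is an eigenvector of
$T_\ell$, or if $n\mapsto a_n$ is multiplicative. By a
\emph{quasimodular form} of weight $w\in\frac12\Z$ and depth $\leq n$ we
mean a sum $\sum_{i=0}^n g_iE_2^i$, where $g_i$ is a holomorphic modular
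form of weight $w-2i$ on some $\Gamma_1(4N)$. Half-integral weights are
understood as in \cite{Sh}.

\begin{thm}\label{main}
Let $\kappa\in\C\setminus\Z_{\leq0}$, and let $f\in\C[[q]]$ be non-zero.
The following are equivalent.
\begin{enumerate}
\item $f$ is holonomic of weight $\kappa$, and is Eulerian at infinitely
many primes.
\item $2\kappa\in\Z$, and $f$ is a finite sum $\sum_{n\geq0}\phi_n$,
with $\phi_n$ quasimodular of weight $\kappa+n$ and depth $\leq n$.
\end{enumerate}
If $\kappa\in\Z_{\leq0}$, then {\rm(1)} holds for $(f,\kappa)$ if and
only if it holds for $(\theta^{1-\kappa}f,2-\kappa)$.
\end{thm}

This is a converse theorem in which a differential equation takes the
place of the functional equations. Convergence of $f$, algebraicity of
the weight, absence of poles and the congruence property are all part
of the conclusion. In Corollary \ref{mult} we apply it to
multiplicative sequences and to Galois representations of any
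dimension.

The closest earlier results that we know are of two kinds. B\'ezivin
\cite{Bz} and Bell, Bruin and Coons \cite{BBC} studied series with
multiplicative coefficients which satisfy a linear differential
equation over $\C(q)$. There the answer involves only powers of $n$ and
periodic functions, and Theorem \ref{main} is the counterpart for
$\GL_2$. Secondly, Serre \cite{Th} and Berger \cite{Be} used the
congruence subgroup property of $\SL_2(\Z[1/\ell])$ to control Hecke
operators on non-congruence forms, and Calegari, Dimitrov and Tang
\cite{CDT} took this further. Their setting is that of finite
monodromy. We borrow their idea in \S\ref{rigid}, together with the use
of Moore's theorem to restrict multiplier systems, as in Deligne
\cite{De2}.

The results have clear limits. We treat only the modular curve, and
only linear equations; we expect that an eigenform satisfying a
non-linear algebraic differential equation is also a twist of a
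classical one, but we cannot prove this. Nor do we decide Coleman's
question whether a classical cuspidal eigenform of weight $k\geq 2$ and
critical slope in the image of $\theta^{k-1}$ must have complex
multiplication.

Here is the idea of the proof, in an example. Let $I_1,I_2$ be the
integrals of two unrelated cusp forms of weight two, and take
$f=I_1I_2$. The exponents in $f$ are sums $n_1+n_2$, and such a sum can
be divisible by $\ell$ when neither $n_1$ nor $n_2$ is. Thus
$\U_\ell f$ involves the pairs $(n_1/\ell,n_2/\ell)$, while $f$ involves
only pairs of integers, and one expects no relation between the two.
This is not yet an argument, because a power series remembers only the
sum of the two exponents. The differential equation, however,
remembers both. Every holonomic series has a \emph{symbol}, modelled on
the leading term of an iterated integral \cite{Ch}, which lies in a
tensor product over $\C$. On the symbol one can translate $\tau$ in each
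factor separately, and then the argument works. It shows that the
equation of an Eulerian series is semisimple. The same relation forces
its simple constituents to be fixed by a large group, and so to be
symmetric powers of the Picard--Fuchs equation.

The paper is arranged as follows. The lemma on tensor products is in
\S\ref{thelemma}. In \S\ref{hol} we describe the differential modules
that we need, prove the rigidity statement, and define symbols. The
theorems are proved in \S\ref{classicality}.

\section{The Tensor Lemma}\label{thelemma}

Let $G=\GL_2^+(\Q)$, and let $B$ be the subgroup of upper triangular
matrices with positive diagonal. Representations of these groups are
complex vector spaces with a right action. Fix a prime $\ell$, and put
\[
t_x=\mat1x01,\qquad \delta=\mat100\ell,\qquad\text{so that}\qquad
\delta t_x=t_{x/\ell}\,\delta .
\]
For $N$ prime to $\ell$, let $\Lambda(N)$ be the kernel of
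$\SL_2(\Z[1/\ell])\ra\SL_2(\Z/N)$. It is dense in $\SL_2(\R)$ and in
$\SL_2(\Q_\ell)$. Its intersection with the open maximal subgroup
$\SL_2(\Z_\ell)$ of $\SL_2(\Q_\ell)$ is $\Gamma(N)$. Hence
\begin{equation}\label{maximal}
\Gamma(N)\text{ is a maximal subgroup of }\Lambda(N).
\end{equation}

\begin{defn}\label{euler}
Let $v$ be a vector fixed by $t_1$ in a representation of $B$. Put
\[
vP_i=\ell^{-i}\sum_{x\in\ell^{-i}\Z/\Z}vt_x,\qquad Q_i=P_i-P_{i+1}.
\]
We say that $v$ is \emph{Eulerian at $\ell$} if there are
$c_0,\dots,c_r\in\C$, with $c_r\neq0$, such that
\begin{equation}\label{rel}
\sum_{i=0}^r c_i\,vQ_i\delta^i=0 .
\end{equation}
\end{defn}

The group $B$ acts on Puiseux series in $q=e^{2\pi i\tau}$ by
substitution in $\tau$. For $f=\sum a_nq^n$ we have
$fQ_i\delta^i=\sum_{\ell\nmid n}a_{\ell^in}q^n$, so this agrees with the
definition in the Introduction. The property is preserved by
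$B$-equivariant maps, and by twisting with a character of $B$ which is
trivial on the $t_x$. Written out, (\ref{rel}) becomes
\begin{equation}\label{rel2}
\sum_g c(g)\,vg=0,\qquad
g=t_x\delta^i,\quad 0\leq i\leq r,\quad x\in\ell^{-i-1}\Z\cap[0,1),
\end{equation}
where $c(\delta^r)=c_r(\ell^{-r}-\ell^{-r-1})$ is not zero.

If $u$ is fixed by $t_N$, $e\geq1$ and $\xi\in\Z/\ell^e$, we put
\[
u[\xi]=\ell^{-e}\sum_{y\in\Z/\ell^e}
\exp(-2\pi i\,\xi y/\ell^e)\,u\,t_{Ny/\ell^e}.
\]
Then $u=\sum_\xi u[\xi]$, and $u$ is fixed by $t_{N/\ell}$ if and only
if $u[\xi]=0$ for all units $\xi$.

\begin{lemma}\label{units}
Assume $\ell\nmid2N$. Let $u$ be a vector in a representation of $G$
which is fixed by $\Gamma(N)$ but not by $\Lambda(N)$. Then
$u[\xi]\neq0$ for every unit $\xi\in\Z/\ell^e$.
\end{lemma}

\begin{proof}
Suppose first that $e=1$. The group $\Gamma'=\delta\Gamma(N)\delta^{-1}$
maps onto $\SL_2(\F_\ell)$ by $\delta\gamma\delta^{-1}\mapsto\gamma$. The
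preimage of the lower triangular group is $\Gamma'\cap\Gamma(N)$, and
$t_{N/\ell}$ maps to a generator of the upper unipotent group. So the
$\Gamma'$-span of $u$ is a quotient of
$\C[\mathbb{P}^1(\F_\ell)]=\C\oplus{\rm St}$, and $u$ is the image of a
point $z$ whose orbit under $t_{N/\ell}$ has $\ell$ elements. For
$\xi\neq0$, the vector $z[\xi]$ is a non-zero element of ${\rm St}$. By
(\ref{maximal}), $u$ is not fixed by $\Gamma'$. As ${\rm St}$ is
irreducible, it maps injectively, and $u[\xi]\neq0$.

For general $e$, it follows that $u[\xi']\neq0$ for some
$\xi'\equiv\xi\bmod\ell$. Since $\ell$ is odd, $\xi=a^2\xi'$ with
$a\in\Z_\ell^\times$. Choose $\gamma\in\Gamma(N)$ congruent to
${\rm diag}(a,a^{-1})$ modulo $\ell^{2e}$. Multiplying the matrices
shows that $t_{Ny/\ell^e}\,\gamma\in\Gamma(N)\,t_{Ny'/\ell^e}$ whenever
$y\equiv a^2y'\bmod\ell^e$. Therefore $u[\xi]=u[\xi']\gamma\neq0$.
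\end{proof}

\begin{lemma}{\bf (The Tensor Lemma).}\label{tensor}
Let $s\geq2$ and $\ell\nmid2N$. Let $V_1$ be a representation of $B$,
and $V_2,\dots,V_s$ representations of $G$. Let $W_i\subset V_i$ be
subspaces such that
\begin{enumerate}
\item $t_N$ fixes $W_1$ pointwise, and $t_{N/\ell}$ fixes no non-zero
vector of $W_1$;
\item for $i\geq2$, $\Gamma(N)$ fixes $W_i$ pointwise, and $\Lambda(N)$
fixes no non-zero vector of $W_i$.
\end{enumerate}
Let $B$ act diagonally on $V_1\ts\cdots\ts V_s$. If
$v\in W_1\ts\cdots\ts W_s$ is fixed by $t_1$ and is Eulerian at $\ell$,
then $v=0$.
\end{lemma}

\begin{proof}
Let $\Q^s$ act on the tensor product by translating each factor
separately. In the definition of $vP_i$ we may take the representatives
$x$ in $N\ell^{-i}\Z$. The vector $vQ_i$ is fixed by $(N\Z)^s$, and hence
$vQ_i\delta^{i-r}$ is fixed by $(N\ell^{i-r}\Z)^s$. Applying
$\delta^{-r}$ to (\ref{rel}), we find that
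\begin{equation}\label{fixed}
vQ_r\text{ is fixed by }(N\ell^{-1}\Z)^s.
\end{equation}

Take $e=r+1$, and decompose each factor, so that
$v=\sum v[\xi_1,\dots,\xi_s]$. Then $vQ_r$ is the sum of the components
for which $\xi_1+\cdots+\xi_s$ has valuation exactly $r$. Suppose
$v\neq0$. By (1), there is a unit $\xi_1$ such that applying $[\xi_1]$ in
the first factor does not kill $v$. By (2) and Lemma \ref{units},
$u\mapsto u[\xi]$ is injective on $W_i$ for every $i\geq2$ and every unit
$\xi$. So $v[\xi_1,\dots,\xi_s]\neq0$ for all units $\xi_2,\dots,\xi_s$.

Since $\ell$ is odd, we can choose $\xi_2,\dots,\xi_{s-1}$ so that
$\zeta=\xi_1+\cdots+\xi_{s-1}$ is a unit. Put $\xi_s=\ell^r-\zeta$ if
$r\geq1$, and $\xi_s=\zeta$ if $r=0$. This gives a non-zero component of
$vQ_r$ in which $\xi_1$ is a unit, contradicting (\ref{fixed}).
\end{proof}

\section{Holonomic $q$-series}\label{hol}

Throughout this section $\kappa$ is a fixed complex number. For regular
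connections and their monodromy we refer to \cite{De1}.

\subsection{Differential modules}
Let $\cF$ be the union of the function fields of the curves $X(N)_\C$.
We view it as a field of functions on the upper half plane $\HH$, and
also as a subfield of $\cK=\bigcup_N\C((q^{1/N}))$. The ring
$\cD=\cF[\partial_\kappa]$ acts on $\cK$, and on meromorphic functions on
$\HH$. For $g=\mat abcd\in G$ put
$\phi|g=(c\tau+d)^{-\kappa}\phi(g\tau)$, with any choice of branch.
The rule $(P\phi)|g=P^g(\phi|g)$ defines an action of $G$ on $\cD$ by
automorphisms. Explicitly, $u^g=u\circ g$ for $u\in\cF$, and
\[
\partial_\kappa^{\,g}=\frac{dj}{d(j\circ g)}
\Big(\partial_\kappa-\frac{\kappa}{12}\frac{d\log u_g}{dj}\Big),
\qquad u_g=\frac{\Delta(g\tau)}{(c\tau+d)^{12}\Delta(\tau)}\in\cF .
\]
The function $u_g$ has no zeros or poles on $\HH$. For $b\in B$ and
$F\in\cK$ we have, in the same way, $(PF)\circ b=P^b(F\circ b)$.

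By a \emph{module} we mean a $\cD$-module of finite dimension over $\cF$.
A holonomic series of weight $\kappa$ generates a module inside $\cK$.
The endomorphisms of a simple module form a finite dimensional division
algebra over $\C$, so they are scalars. We write $Mg$ for the transport
of $M$ along $P\mapsto P^g$. We say that $M$ has \emph{level} $N\geq3$ if,
in some basis, the matrix of $\partial_\kappa$ has entries in
$\C(X(N))$. Every module has some level $N$, and then $M\gamma\cong M$ for
$\gamma\in\Gamma(N)$.

Let $\tG(N)$ be the preimage of $\Gamma(N)$ in the universal cover of
$\SL_2(\R)$. This cover acts on functions in weight $\kappa$, and a
suitable generator $z$ of $\pi_1(\SL_2(\R))$ acts by $e^{2\pi i\kappa}$.
Let $\rho\colon\tG(N)\ra\GL(W)$ be a finite dimensional representation
with $\rho(z)=e^{2\pi i\kappa}$. Let $M(\rho)$ be the space of
meromorphic functions $\Phi\colon\HH\ra W$ which have at most
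exponential growth at the cusps, and satisfy
$\Phi|\gamma=\rho(\gamma)\Phi$ for all $\gamma$ in some $\tG(N')$. After
division by $\eta^{2\kappa}$, the Riemann--Hilbert correspondence gives
the following facts. Every module of level $N$ which is non-singular on
$\HH$ and regular at the cusps is of the form $M(\rho)$. The
homomorphisms between two such modules are the linear maps which
intertwine the representations on some $\tG(N')$. Finally,
$M(\rho)g\cong M(\rho^g)$ for $g\in\SL_2(\Q)$, where
$\rho^g(\gamma)=\rho(g\gamma g^{-1})$.

\subsection{The standard modules}\label{standard}
In this subsection we assume $2\kappa\in\Z$. Let
$\vartheta=\sum_{n\in\Z}q^{n^2}$. Recall that the transform of
$\vartheta$ in weight $1/2$ by any element of $G$ lies in $\vartheta\cF$.
Let $\chi_\kappa$ be the multiplier system of $\vartheta^{2\kappa}$, and
let $L_n={\rm Sym}^n\C^2$. The \emph{standard modules} are
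\[
S_n=M(L_n\ts\chi_\kappa),\qquad n\geq0 .
\]
They are simple and pairwise non-isomorphic. The formula
$(\Phi b)(\tau)=b^{-1}\Phi(b\tau)$ defines an action of $B$ on $S_n$,
compatible with its action on $\cD$. The column vectors
$e_1=(\tau,1)^t$ and $e_2=(1,0)^t+\frac{\pi i}{6}E_2\,e_1$ form a basis
of $\C^2$ at each point, and transform under $\SL_2(\Z)$ in weights $-1$
and $1$. So the elements of $S_n$ are the sums
\begin{equation}\label{coords}
\Phi=\sum_{i=0}^n g_i\,e_1^{n-i}e_2^i,\qquad
g_i\in\vartheta^{2(\kappa+n-2i)}\cF .
\end{equation}
Let $\pr\colon L_n\ra\C$ be the $n$-th power of the second coordinate.
It induces an embedding of $\cD$-modules
\[
\pr\colon S_n\ra\cK,\qquad
\pr(\Phi)=\sum_i g_i\,(\pi i E_2/6)^i,
\]
which is $B$-equivariant up to a character trivial on the $t_x$. The
monodromy of $S_n$ at $\infty$ is a single unipotent Jordan block.
Hence $\Hom_\cD(S_n,\cK)=\C\cdot\pr$.

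\begin{lemma}\label{noinv}
{\rm (a)} If $\kappa\notin\Z_{\leq0}$, then $\pr(S_n)$ contains no
non-zero constant.

{\rm (b)} The action of $B$ on $\Ext^1_\cD(S_m,S_n)$ extends to $G$. Every
vector is fixed by some $\Gamma(N)$, and no non-zero vector is fixed by
a group $\Lambda(N)$, for any $\ell$.
\end{lemma}

\begin{proof}
(a) For $\gamma$ in a congruence subgroup, the functions
$\pr(\Phi)|\gamma$ lie in the span of the coordinates of $\Phi$. The
functions $1|\gamma=(c\tau+d)^{-\kappa}$ span an infinite dimensional
space unless $\kappa\in\Z_{\leq0}$.

(b) The multipliers cancel, and the group in question is the de Rham
cohomology of $\cF$ with coefficients in $L_m^\vee\ts L_n$. It consists
of the meromorphic one-forms with values in $L_m^\vee\ts L_n$ which are
equivariant under a congruence subgroup and meromorphic at the cusps,
modulo the differentials of such functions. This gives the first two
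assertions. For the last, we may replace $L_m^\vee\ts L_n$ by a summand
$L_c$. Take a class fixed by $\Lambda(N)$. The points of $\HH$ at which it
has a residue form a discrete set stable under the dense subgroup
$\Lambda(N)$ of $\SL_2(\R)$, so there are none. Taking periods embeds the
classes without residues, equivariantly, in
$\varinjlim H^1(\Gamma(N'),L_c)$. By the Eichler--Shimura isomorphism,
this is the sum of the space of modular forms of weight $c+2$ and the
conjugate of the space of cusp forms. A form of positive weight which
is fixed by $\Lambda(N)$ is fixed by $\SL_2(\R)$, and so it is zero.
\end{proof}

\subsection{Rigidity}\label{rigid}
Now $\kappa$ is again arbitrary. We use two known theorems.

\begin{thm}{\bf (Mennicke \cite{Me}, Serre \cite{Se}).}\label{serre}
A finite dimensional complex representation of $\Lambda(N)$ agrees, on
some $\Lambda(N')$ with $\ell\nmid N'$, with an algebraic representation
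of $\SL_2$.
\end{thm}

\begin{thm}{\bf (Moore \cite{Mo}).}\label{moore}
Let $A$ be a countable discrete abelian group. A topological central
extension of $\SL_2(\A)$ by $A$ which splits over $\SL_2(\Q)$ is the
push-out of the metaplectic double cover along a homomorphism
$\{\pm1\}\ra A$.
\end{thm}

A \emph{multiplier} of weight $\kappa$ is a character $\chi$ of some
$\tG(N)$ with $\chi(z)=e^{2\pi i\kappa}$. We identify two multipliers if
they agree on some $\tG(N')$. The action of $\SL_2(\Q)$ on multipliers by
conjugation extends to an action of $\SL_2(\A_f)$ with open stabilizers.

\begin{lemma}\label{multiplier}
If a multiplier $\chi$ of weight $\kappa$ is fixed by $\SL_2(\Q_\ell)$,
then $2\kappa\in\Z$ and $\chi=\chi_\kappa$.
\end{lemma}

\begin{proof}
Let $A\subset\C^\times$ be a countable subgroup containing the roots of
unity and the values of $\chi$, with the discrete topology. Let $H$ be
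the stabilizer of $\chi$ in $\SL_2(\A_f)$, and let $\tilde H_\Q$ be the
preimage of $H\cap\SL_2(\Q)$ in the universal cover of $\SL_2(\R)$. Put
\[
E=(\tilde H_\Q\times A)/\langle(z,\chi(z))\rangle .
\]
Because $H$ fixes $\chi$, the graphs of $\chi$ over the groups $\tG(N)$
form a basis of neighbourhoods of $1$ for a group topology on $E$. The
completion $\hat E$ is a central extension of $H$ by $A$, and the closure
of a graph is a splitting $\sigma$ over a compact open subgroup
$K_\ell K^\ell$. Let $e(\chi)$ be the class of the restriction of
$\hat E$ to $\SL_2(\Q_\ell)$. Then $e(\chi\chi')=e(\chi)+e(\chi')$. Also
$e(\chi^g)=e(\chi)$ for $g\in\SL_2(\Q)$, since inner automorphisms
preserve the class of a central extension.

We claim that
\begin{equation}\label{claim}
\chi(z)=1\text{ and }e(\chi)=0\quad\Longrightarrow\quad\chi=1 .
\end{equation}
Indeed, in this case $E=(H\cap\SL_2(\Q))\times A$. Choose a continuous
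splitting over $\SL_2(\Q_\ell)$. As this group is perfect, the splitting
commutes with $\sigma(K^\ell)$. We obtain a continuous splitting over
$\SL_2(\Q_\ell)K^\ell$, and it agrees with $\sigma$ near $1$ because $A$
is discrete. On a suitable $\Lambda(N)$ it is the graph of a character,
which agrees with $\chi$ on a congruence subgroup. Theorem \ref{serre}
now gives (\ref{claim}).

Applying (\ref{claim}) to $\chi^g/\chi$ shows that $\SL_2(\Q)$ fixes
$\chi$. So $H=\SL_2(\A_f)$. Let $E_\infty$ be defined as $E$ was, but
using the whole universal cover of $\SL_2(\R)$. The extensions $\hat E$
and $E_\infty$ have the same restriction to $\SL_2(\Q)$. Their difference
is therefore an extension of $\SL_2(\A)$ to which Theorem \ref{moore}
applies. At the real place we see that the resulting homomorphism sends
$-1$ to $\chi(z)$. Hence $\chi(z)=\pm1$, that is, $2\kappa\in\Z$, and
$e(\chi)$ depends only on $\chi(z)$. The multiplier $\chi_\kappa$ is also
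fixed by $\SL_2(\Q)$. So $e(\chi)=e(\chi_\kappa)$, and (\ref{claim})
applies to $\chi/\chi_\kappa$.
\end{proof}

\begin{prop}\label{rigidity}
Let $M,M'$ be simple modules of level $N$, and let $\ell\nmid N$. Assume
that $M\cong M'h$, where $h=t_x\delta^i$ with $x\in\Z[1/\ell]$ and
$i\in\Z$, and where $h$ is not a power of $t_1$. Then $2\kappa\in\Z$ and
$M$ is standard.
\end{prop}

\begin{proof}
The isomorphism class of $M$ is fixed by the subgroups $\Gamma(N)$ and
$h^{-1}\Gamma(N)h$ of $\Lambda(N)$. The second is not contained in the
first, since $h\notin\Q_\ell^\times\GL_2(\Z_\ell)$. By (\ref{maximal}),
the class is fixed by $\Lambda(N)$.

The points of $\HH$ at which the formal completion of $M$ is a
non-trivial connection form a discrete set. It is stable under
$\Lambda(N)$, and hence empty. Next, the largest slope of
$M\ts_\cF\cK$, measured with respect to $q$, is multiplied by $\ell^{2m}$
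under ${\rm diag}(\ell^m,\ell^{-m})$. This matrix is in $\Lambda(N)$ for
some $m>0$. So the slope is zero, and $M$ is regular at $\infty$. Since
$\SL_2(\Z)$ normalizes $\Lambda(N)$, the same holds for $M\gamma$ for all
$\gamma\in\SL_2(\Z)$, and $M$ is regular at every cusp. Thus
$M\cong M(\rho)$, with $\rho\colon\tG(N)\ra\GL(W)$ irreducible on every
$\tG(N')$.

By Schur's lemma, for each $g\in\Lambda(N)$ there is a unique
$\bar\rho(g)\in\PGL(W)$ which conjugates $\rho$ to $\rho^g$ on some
$\tG(N')$. This defines a homomorphism $\Lambda(N)\ra\PGL(W)$ extending
the projectivization of $\rho$. Apply Theorem \ref{serre} to its action
on ${\rm End}(W)$. We find that $\bar\rho$ agrees on some $\Lambda(N_1)$
with an algebraic homomorphism $\SL_2\ra\PGL(W)$. The latter lifts to an
irreducible representation of $\SL_2$, which identifies $W$ with some
$L_n$. So $\rho=L_n\ts\chi$ on $\tG(N_1)$ for a multiplier $\chi$, and by
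the definition of $\bar\rho$ this multiplier is fixed by $\Lambda(N_1)$.
The closure of $\Lambda(N_1)$ in $\SL_2(\A_f)$ contains $\SL_2(\Q_\ell)$,
and Lemma \ref{multiplier} completes the proof.
\end{proof}

\subsection{Symbols}
Let $\cH$ be the union of all modules contained in $\cK$. Put $\cH_0=0$,
and define $\cH_s$ by requiring $\gr_s=\cH_s/\cH_{s-1}$ to be the socle
of $\cH/\cH_{s-1}$. These subspaces exhaust $\cH$ and are stable under
$B$. We have
\[
\gr_s=\bigoplus_M M\ts_\C\Hom(M,\gr_s),
\]
where $M$ runs over the isomorphism classes of simple modules. For
$s\geq2$, the socle of $\cH_s/\cH_{s-2}$ is $\gr_{s-1}$. Hence the
connecting map
\[
\Hom(M,\gr_s)\ra\Ext^1(M,\gr_{s-1})
=\bigoplus_{M'}\Ext^1(M,M')\ts_\C\Hom(M',\gr_{s-1})
\]
is injective. Iterating, we obtain an injection, the \emph{symbol map},
\begin{equation}\label{symbol}
\gr_s\hookrightarrow\bigoplus_{\bM=(M_1,\dots,M_s)}T(\bM),
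\end{equation}
where, with all tensor products taken over $\C$,
\[
T(\bM)=M_1\ts\Ext^1(M_1,M_2)\ts\cdots\ts\Ext^1(M_{s-1},M_s)
\ts\Hom(M_s,\cK).
\]
Each $M_i$ occurs once covariantly and once contravariantly, and has
only scalar automorphisms. So $T(\bM)$ depends, up to canonical
isomorphism, only on the classes of the $M_i$. By transport of
structure, $b\in B$ induces an isomorphism $T(\bM)\ra T(\bM b)$, and
(\ref{symbol}) is $B$-equivariant. If all the $M_i$ are standard, then
$B$ preserves $T(\bM)$, and acts on it by the tensor product of the
actions described in \S\ref{standard}.

\section{Classicality of holonomic eigenforms}\label{classicality}

\subsection{Proof of Theorem \ref{main}}
We first dispose of the easy assertions. If $\kappa\in\Z_{\leq0}$, then
Bol's identity gives $\theta^{1-\kappa}=(\theta j)^{1-\kappa}P$ for a
non-zero $P\in\C(j)[\partial_\kappa]$. Multiplication by $\theta j$
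identifies the holonomic series of a given weight with those of weight
two more. Also $\U_\ell\theta=\ell\theta\U_\ell$. The last sentence of
the theorem follows.

If (2) holds, then $f\in\sum_n\pr(S_n)$ is holonomic. Quasimodular forms
are sums of derivatives of modular forms and of $E_2$. So those of a
given weight, and of a given level divisible by $4\ell$, form a finite
dimensional space stable under $\U_\ell$. Hence $f$ is Eulerian at every
prime.

From now on assume (1), with $\kappa\notin\Z_{\leq0}$, and let
$\mathcal{L}$ be the infinite set of primes at which $f$ is Eulerian. Let
$s\geq1$ be minimal with $f\in\cH_s$, and let $v=\sum_{\bM\in\Sigma}v_\bM$
be the symbol of $f$. Here $\Sigma$ is finite and non-empty, and each
$v_\bM\in T(\bM)$ is non-zero. The vector $v$ is fixed by $t_1$, and is
Eulerian at every $\ell\in\mathcal{L}$.

\begin{lemma}
We have $2\kappa\in\Z$, and every $\bM\in\Sigma$ consists of standard
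modules.
\end{lemma}

\begin{proof}
Let $N$ be a common level for the modules occurring in $\Sigma$, and
choose $\ell\in\mathcal{L}$ prime to $N$. In (\ref{rel2}), the non-zero
term $c(\delta^r)v_\bM\delta^r$ lies in $T(\bM\delta^r)$, and some other
term must lie there too. So $\bM'g\cong\bM\delta^r$ for some
$\bM'\in\Sigma$ and some $g=t_x\delta^i\neq\delta^r$ with $0\leq x<1$.
Apply Proposition \ref{rigidity} to each entry, with
$h=t_x\delta^{i-r}$.
\end{proof}

It follows that each $v_\bM$ separately is fixed by $t_1$ and is Eulerian
at every $\ell\in\mathcal{L}$.

\begin{lemma}
We have $s=1$.
\end{lemma}

\begin{proof}
Suppose $s\geq2$, and take $\bM\in\Sigma$. The last factor of $T(\bM)$ is
a line on which the $t_x$ act trivially, so we may omit it. Call the
other factors $V_1,\dots,V_s$, and choose finite dimensional subspaces
$W_i\subset V_i$ with $v_\bM\in W_1\ts\cdots\ts W_s$. Choose $N$ such that
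$\pr(W_1)\subset\C((q^{1/N}))$ and $\Gamma(N)$ fixes $W_2,\dots,W_s$
pointwise. By Lemma \ref{noinv}(b), condition (2) of the Tensor Lemma
holds for every $\ell\nmid N$.

By Lemma \ref{noinv}(a), there is a finite set of non-zero integers $m$
such that an element of $\pr(W_1)$ is determined by its coefficients at
the $q^{m/N}$. If $\ell$ divides none of these $m$, then condition (1)
holds. Taking $\ell\in\mathcal{L}$ large, we get $v_\bM=0$, a
contradiction.
\end{proof}

We now know that $f=\sum_n\pr(\Phi_n)$, where $\Phi_n\in S_n$ is fixed by
$t_1$ and is Eulerian at every $\ell\in\mathcal{L}$. It remains to remove
the poles.

\begin{lemma}
Let $\Phi\in S_n$ be fixed by $t_1$ and Eulerian at infinitely many
primes. Then the forms $g_i$ in {\rm(\ref{coords})} are holomorphic on
$\HH$ and at the cusps.
\end{lemma}

\begin{proof}
We may assume $\Phi\neq0$. Relation (\ref{rel2}) has the form
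\begin{equation}\label{rel3}
\sum_{m=0}^r\ \sum_{x\in\ell^{-m-1}\Z\cap[0,1)}
C_{m,x}\,\Phi(\ell^{-m}\tau+x)=0,
\end{equation}
with constant matrices $C_{m,x}$, of which $C_{r,0}$ is invertible.

Suppose that $\Phi$ has a pole in $\HH$. The poles of largest imaginary
part form a non-empty finite set modulo $\Z$. Choose $\ell$ so large that
no two of them differ by an element of $\Z[1/\ell]\setminus\Z$, and let
$\tau_0$ be one of them. Then the term $(r,0)$ is the only term of
(\ref{rel3}) with a pole at $\ell^r\tau_0$, which is impossible.

For $u=a/c\in\Q$ in lowest terms, put
\[
\mu(u)=\lim_{y\ra0^+}y\log\|\Phi(u+iy)\|=2\pi\,\nu(u)/c^2 .
\]
Here $-\nu(u)$ is the least exponent of $q$ in the expansions of the
$g_i$ at the cusp $u$, taken with respect to a matrix in $\SL_2(\Z)$. The
function $\nu$ takes finitely many values. Suppose that some $g_i$ has a
pole at a cusp. Then $\mu$ has a positive maximum, attained on a finite
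set modulo $\Z$. Let $u_0$ be in this set, and choose $\ell$ as before.
On the line $\tau=\ell^ru_0+iy$, the term $(m,x)$ of (\ref{rel3}) grows at
rate at most $\ell^m\mu(\ell^{r-m}u_0+x)$. For $(m,x)\neq(r,0)$ this is
smaller than $\ell^r\mu(u_0)$, which is the exact rate of the term
$(r,0)$. Again we have a contradiction.
\end{proof}

The $g_i$ are fixed by $t_1$, and $t_1$ and $\Gamma(N)$ generate
$\Gamma_1(N)$. So $\phi_n=\pr(\Phi_n)$ is quasimodular of weight
$\kappa+n$ and depth $\leq n$. This proves Theorem \ref{main}. \qed

\subsection{Eigenforms}
The spaces $\pr(S_n)$ are $B$-stable and their sum is direct. So any
linear relation among the $B$-translates of $f$ holds for each $\phi_n$.
We use this first to exclude half-integral weights.

\begin{lemma}\label{half}
Let $f=\sum a_nq^n\neq0$ be holonomic of weight $\kappa$. Assume that for
almost all $\ell$ there is $\lambda_\ell$ with
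$a_{\ell n}=\lambda_\ell a_n$ for all $n$ prime to $\ell$, and that
$\lambda_\ell\neq0$ for infinitely many $\ell$. Then $\kappa\in\Z$.
\end{lemma}

\begin{proof}
If not, then $\kappa\in\frac12+\Z$ by Theorem \ref{main}. Choose
$\Phi_n\neq0$, and let $g$ be its last non-zero coordinate in
(\ref{coords}). It is a form of half-integral weight on some
$\Gamma_1(4N)$. The group $B$ acts by characters on $e_1$, and on $e_2$
modulo $e_1$. Hence, for almost all $\ell$,
\[
(1-\V_\ell\U_\ell)\U_\ell\, g=\lambda'_\ell\,(1-\V_\ell\U_\ell)g,
\]
where $\lambda'_\ell$ is $\lambda_\ell$ times a power of $\ell$. In
half-integral weight, each of $\U_\ell$ and $\V_\ell$ multiplies the
nebentypus by $\left(\frac{\ell}{\cdot}\right)$ \cite[\S1]{Sh}. For
$\ell\nmid2N$, the two sides therefore transform by different characters
of $\Gamma_1(4N)\cap\Gamma_0(\ell^2)$, and both vanish. As $g$ is not
constant, $(1-\V_\ell\U_\ell)g\neq0$ for large $\ell$. So
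$\lambda_\ell=0$ for large $\ell$, contrary to the assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{padic}]
Fix an isomorphism $\bar\Q_p\cong\C$. Either condition implies that $f$
is holonomic, by Theorem \ref{main}. Conversely, assume that $f$ is
holonomic of weight $\kappa$. For almost all $\ell$ we have
\[
(\U_\ell+c_\ell\V_\ell)f=\lambda_\ell f .
\]
The $\lambda_\ell$ are the Frobenius traces of a continuous
two-dimensional Galois representation (see \cite{Go}). By Chebotarev's
theorem, infinitely many of them are $p$-adically close to $2$. Lemma
\ref{half} shows that $\kappa\in\Z$, and so
$c_\ell=\epsilon(\ell)\ell^{\kappa-1}$ for a Dirichlet character
$\epsilon$. If $\kappa\leq0$, then $\theta^{1-\kappa}f$ satisfies
relations of the same form in weight $2-\kappa$. We may therefore assume
$\kappa\geq1$.

Write $f=\sum\phi_n$ as in Theorem \ref{main}. Choose $N$ divisible by
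the levels of the $\phi_n$ and by the modulus of $\epsilon$. For
$\ell\equiv1\bmod N$, the operator $\U_\ell+\ell^{\kappa+n-1}\V_\ell$
preserves the finite dimensional space of quasimodular forms of weight
$\kappa+n$ on $\Gamma_1(N)$. On the other hand, for almost all such
$\ell$, the form $\phi_n$ is an eigenvector of
$\U_\ell+\ell^{\kappa-1}\V_\ell$. If $n>0$, we conclude that this space
contains $\phi_n(q^\ell)$ for infinitely many $\ell$. Then $\phi_n$ is
constant, and it vanishes by Lemma \ref{noinv}(a). So $f=\phi_0$ is a
modular form of weight $\kappa$.
\end{proof}

\begin{cor}\label{mult}
{\rm (a)} Let $n\mapsto a_n$ be multiplicative, with $a_\ell\neq0$ for
infinitely many primes. Assume that $a_0+\sum_{n\geq1}a_nq^n$ is
holonomic of some weight, for some $a_0$. Then there are integers $m$
and $N\geq1$, and a normalized eigenform $g$ which is either classical or
a multiple of $E_2$, such that $a_n=n^ma_n(g)$ for all $n$ prime to $N$.

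{\rm (b)} Let $\rho\colon{\rm Gal}(\bar\Q/\Q)\ra\GL_d(\bar\Q_p)$ be
continuous, irreducible, and unramified outside a finite set $S$ of
primes. Write $L^S(\rho,s)=\sum a_nn^{-s}$ for its formal Euler product.
Then $\sum n^ma_nq^n$ is holonomic for some $m\in\Z$ and some weight if
and only if $d=2$ and $\rho$ is a Tate twist of the representation
attached to a cuspidal newform.
\end{cor}

\begin{proof}
(a) The weight is an integer by Lemma \ref{half}. By Theorem \ref{main},
on the integers prime to some $N$ the function $a_n$ is a finite linear
combination of functions $n^ma_n(g)$ of the stated kind. Multiplicative
functions are linearly independent provided that no two of them agree
away from a finite set of primes \cite{KMP}. The assertion follows.

(b) Suppose that the series is holonomic. Chebotarev's theorem shows that
(a) applies, and then that $\rho$ is a Tate twist of the semisimple
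representation attached to $g$. As $\rho$ is irreducible, $g$ is
cuspidal. The converse holds because removing finitely many Euler
factors from a newform leaves a modular form.
\end{proof}

\end{document}
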